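\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\begin{document}
\title{Stochastic Ricci Flow as a Limit of\\ Regularized Stochastic PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The stochastic Ricci flow (SRF) of Dub\'edat and Shen is formally a quasilinear stochastic heat equation which is critical for scaling. We prove that on a flat torus, for every noise strength $\sigma<2\sqrt\pi$, the solutions of this equation with mollified coefficients converge in law to the SRF. Besides a power of the mollification scale, the coefficients need a finite renormalization, given by a homogenization problem over the Gaussian free field. The limit is independent of the driving noise, so no subsequence of the approximations converges pathwise. We also show that the conformal factor of the SRF is continuous in time.
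\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Lambda$ be a torus with a flat metric $g_0$. Adding to the Ricci flow of $g=e^{2\phi}g_0$ a noise which is white for $g$ leads to
\begin{equation}\label{e:formal}
\partial_t\phi=e^{-2\phi}\Delta\phi+\sigma e^{-\phi}\xi ,
\end{equation}
where $\xi$ is a Euclidean space-time white noise. This is the \emph{stochastic Ricci flow} (SRF) of Dub\'edat and Shen \cite{DS}, the intrinsic Langevin dynamic of Liouville conformal field theory. We omit the constant drift $-\lambda$, which is restored by passing to $\phi_{u(t)}-\lambda t$ with $u'=e^{2\lambda t}$.

At a fixed time $\phi$ should look like a Gaussian free field (GFF), so neither product in \eqref{e:formal} is defined. In \cite{DS} the area measure $A_t={:}e^{2\phi_t}{:}\,dx$ is constructed directly from a Dirichlet form. It satisfies
\begin{equation}\label{e:weak}
dA_t(f)=2\phi_t(\Delta f)\,dt+2\sigma A_t(f^2)^{1/2}d\beta_t^f
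\end{equation}
for smooth $f$, until its total mass vanishes. This construction involves neither $\xi$ nor a regularization of \eqref{e:formal}. Two basic problems are therefore left open in \cite[Section~5]{DS}. Is the process the limit of renormalized approximations of \eqref{e:formal}? If so, is it a function of their noise? For the approximation by mollified coefficients proposed there, we show that the answers are yes and no.

\subsection{Gaussian multiplicative chaos and the flow}

\paragraph{Conventions.} Put $\sigma=\sqrt\pi\gamma$ and $\phi=\gamma X/2$, with $0<\gamma<2$. Write $(h,k)_\nabla=\frac1{2\pi}\int\nabla h\cdot\nabla k$. Let $\nu$ be the $\sigma$-finite law of $X=X^0+c$, where $X^0$ is the mean-zero GFF for this inner product and $c$ has Lebesgue measure. We realize $\nu$ on $\Phi=H^{-s}(\Lambda)$, where $s\in(0,1/2)$ is arbitrary.

Fix a smooth radial probability density $\rho$ supported in the unit disc, and set $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$, $X_\eps=\rho_\eps*X$ and
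\[
a=a_\eps=c_\rho\,\eps^{\gamma^2/2}e^{\gamma X_\eps},\qquad
c_\rho=\exp\Big(\frac{\gamma^2}2\iint\rho(x)\rho(y)\log|x-y|\,dx\,dy\Big).
\]
The measures $M_\eps=a_\eps\,dx$ converge to the Gaussian multiplicative chaos (GMC) $M=\mathbf M(X)$. Conversely, $M$ determines $X$ \cite{BSS}.

\paragraph{The Dirichlet form.} Let $\mc X$ be the space of nonzero finite measures on $\Lambda$, with the weak topology. Let $\mc C$ consist of the functions $F=q(M(f_0),\dots,M(f_k))$ with $f_j$ smooth, $f_0=1$ and $q\in C_c^2((0,\infty)\times\R^k)$. Set
\[
DF=\gamma\sum_j\partial_jq\,f_j,\qquad \mc E(F)=\int M(|DF|^2)\,d\nu .
\]
By \cite[Section~3]{DS} this form is closable, and its closure is a regular strongly local Dirichlet form on $\mc X$. The SRF is the diffusion associated with $2\pi\mc E$. Its conformal factor is $\phi_t=\frac\gamma2\mathbf M^{-1}A_t$.

\subsection{Critical stochastic PDEs}

Solution theories for quasilinear singular equations, such as \cite{OW,GH}, need subcriticality: the nonlinearity must fade at small scales. In \eqref{e:formal}, a dilation of space is absorbed by adding a constant to $\phi$, and $\sigma$ does not change. The later construction of stochastic conformal flows in even dimensions \cite{Pia} also uses Dirichlet forms. We know of no earlier convergence theorem for a mollification of \eqref{e:formal}, even for small $\sigma$.

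The nearest analogue is the critical two-dimensional stochastic heat flow \cite{CSZ}, whose independence of the driving noise was proved in \cite{GT,CD}. That equation is linear and its coupling is tuned to zero with the cutoff. Here the equation is quasilinear and $\sigma$ is fixed. For convergence of Dirichlet forms with a field-dependent mobility in the setting of thin-film equations, see \cite{GOS}.

\subsection{Main result}

For $\kappa>0$ consider the It\^o equation
\begin{equation}\label{e:reg}
\begin{gathered}
\partial_t\phi^\eps=b_\eps(\phi^\eps)\big(\Delta\phi^\eps-\sigma^2\rho_\eps(0)\big)+\sigma\sqrt{b_\eps(\phi^\eps)}\,\xi,\\
b_\eps(\phi)=\frac\kappa{a_\eps}=\frac\kappa{c_\rho}\,\eps^{-\sigma^2/2\pi}e^{-2\rho_\eps*\phi}.
\end{gathered}
\end{equation}
The counterterm vanishes if $\rho(0)=0$, as for a smoothed circle average. Let $A^\eps_t$ be the measure $M_\eps$ of the field $\phi^\eps_t$. The \emph{frozen-coefficient scheme} $\phi^{\eps,\delta}$ solves the same equation with coefficient $b_\eps(\phi^{\eps,\delta}_{k\delta})$ on each interval $[k\delta,(k+1)\delta)$.

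Since the SRF dies in finite time, we use stopped processes. A process is \emph{stopped at level $K$} when its total area first leaves $(1/K,K)$.

\begin{Thm}\label{t:main}
Let $0<\sigma<2\sqrt\pi$. There is a constant $\kappa\in(0,1)$, given by \eqref{e:kappa}, with the following properties. Let the initial field be independent of $\xi$, with law absolutely continuous with respect to $\nu$, and let $A$ be the SRF started from its GMC.
\begin{enumerate}
\item[(i)] The conformal factor $\phi$ of $A$ has a version which is continuous in $H^{-s}$ until extinction. For every $K>1$, the processes stopped at level $K$ satisfy
\[
(\phi^\eps,A^\eps)\longrightarrow(\phi,A)\quad\text{in law in }C([0,\infty),H^{-s}\times\mc X)\text{ as }\eps\to0 .
\]
\item[(ii)] The convergence holds jointly with $\xi$, and in the limit $(\phi,A)$ is independent of $\xi$. For $K$ large, no subsequence of the stopped processes $A^\eps$ converges in probability.
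\item[(iii)] There are $\delta_0(\eps)>0$ such that (i) and (ii) hold for the frozen-coefficient scheme as $\eps\to0$ with $\delta\le\delta_0(\eps)$, with $H^{-3}$ in place of $H^{-s}$.
\end{enumerate}
\end{Thm}

For such initial data this answers Questions 2 and 7 of \cite{DS} positively, the exponents in Question 7 being $(-\sigma^2/2\pi,-\sigma^2/4\pi)$. It answers Question 9 negatively for this scheme. Since $\kappa<1$, Wick ordering alone would give the flow at the wrong speed.

\paragraph{Method.} Equation \eqref{e:reg} is reversible, and we prove convergence of its Dirichlet form by the variational method of Mosco \cite{Mo}. The constant $\kappa$ appears because $a_\eps(x)$ is not the derivative of a functional of the field. The problem thus resembles a non-gradient particle system \cite{Va}. Our cell problem (Section~\ref{s:cell}) is modelled on the dual subadditive quantities of \cite{AKM,GGM}.

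The main difficulty is that $\int dx/a_\eps$ is of order $\eps^{-\gamma^2}$. Even a smooth linear functional of $X$ has diverging energy, so a corrector cannot be cut off by conditioning on part of the field. In Section~\ref{s:read} we approximate linear functionals \emph{uniformly} by functions of bounded energy. In Section~\ref{s:loc} we condition on noisy observations of these functions at all scales near the cut. These observations screen the long-range correlations of the GFF at negligible cost.

\section{The regularized equation}

We write the proofs for $\Lambda=\R^2/\Z^2$. On another flat torus one replaces squares by parallelograms, and only constants change. Constants do not depend on $\eps$, except in Section~\ref{s:fixed}.

\subsection{Notation and Gaussian estimates}

The derivative of $F$ in the direction $h$ is written $D_hF=\int h\,\partial F\,dx$. For a function $\omega(X,x)$ and $U\subset\Lambda$, set
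\[
|\omega|_U^2=\int_U\frac{\omega^2}{a}\,dx,\qquad \Gamma(F)=|\partial F|_\Lambda^2,\qquad \mc E_\eps(F)=\int\Gamma(F)\,d\nu .
\]
Let $m_Q$ be the average of $X$ over a square $Q$, and let $\mc F_U$ be generated by the field outside $U$. Put $\Omega_K^\eps=\{1/K\le M_\eps(1)\le K\}$; its measure is $2\gamma^{-1}\log K$. We fix a smooth cutoff $\chi$ with $\ind_{[-1,1]}\le\chi\le\ind_{[-2,2]}$, and set $H(u)=\int_0^u\chi$.

The letter $S$ denotes a dyadic square of side at most $1/16$, and $S^*=S+(\frac12,\frac12)$. Let $\P_S=(2\pi)^{-1/2}\exp(-m_{S^*}^2/2)\,\nu$, a centered Gaussian probability measure. Let $\P^\C$ be the law of the whole-plane GFF whose covariance in the unit disc is $-\log|x-y|$. When comparing the two, we center $S$ at the origin. Call $g$ \emph{homogeneous} if $g(X+c)=e^{\gamma c}g(X)$. For such $g\ge0$, integrating out $c$ gives
\begin{equation}\label{e:zero}
\int_{\Omega_K^\eps}g\,d\nu\le\frac K\gamma\,\E_S\Big[\frac g{M_\eps(1)}\Big].
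\end{equation}

We use the following standard facts; see \cite{BP,RV} for the first two.
\begin{enumerate}
\item[(G1)] If $U\subset3S$ is a disc or a square, then under $\nu$, $\P_S$ and $\P^\C$, the field in $U$ given $\mc F_U$ is a Dirichlet GFF plus the harmonic extension of the outside field. Modulo constants, the restrictions of $\P_S$ and $\P^\C$ to $3S$ are equivalent.
\item[(G2)] Let $Y$ be a centered Gaussian field on a unit square, with covariance at most $C-\log(|x-y|+t)$. For $-\infty<p<4/\gamma^2$, the $p$-th moment of $\int e^{\gamma Y-\gamma^2\E Y^2/2}$ is bounded uniformly in $t\in(0,1)$.
\item[(G3)] \cite{Sh} Let $Y_n$ be such fields, obtained from $X$ by linear maps converging strongly to the embedding of the Cameron--Martin space in $L^2$. If their covariances converge in measure to that of $X$, their normalized exponentials converge to the normalized GMC of $X$, in $L^1$ after testing against a bounded function.
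\item[(G4)] \cite{Pis} For a Gaussian measure, $\E|F-\E F|$ is at most $\sqrt{\pi/2}$ times the expected Cameron--Martin norm of the gradient of $F$.
\end{enumerate}

For the Dirichlet GFF in $U\subset S$, the norm in (G4) is $\|\partial F\|_{H^{-1}(U)}$. Define
\[
T(u)=\sup_x\int\log_+\frac u{|x-y|}\,a(y)\,dy=\sup_x\int_0^uM_\eps(B(x,v))\frac{dv}v .
\]
By (G1) and Schur's test, for $0<u<1$,
\begin{equation}\label{e:trace}
\begin{aligned}
\|\omega\|^2_{H^{-1}(U)}&\le\iint_{U\times U}\log\frac1{|x-y|\vee u}\,\omega(x)\omega(y)\,dx\,dy+T(u)|\omega|_U^2\\
&\le\big(M_\eps(U)\log\tfrac1u+T(u)\big)|\omega|_U^2 .
\end{aligned}
\end{equation}
For $1<p<4/\gamma^2$, (G2) and scaling give $\E_SM_\eps(q)^p\le Cv^{2+(p-1)(2-p\gamma^2/2)}$ for each square $q$ of side $v$. Summing over a grid bounds the expected maximal mass by a positive power of $v$. Hence
\begin{equation}\label{e:T}
\E_ST(u)\le Cu^c\quad\text{for some }c>0 .
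\end{equation}

\subsection{Solution at fixed cutoff}\label{s:fixed}

A \emph{cylinder function} is $q(X(1),X(f_1),\dots,X(f_k))$ with $f_j$ smooth and $q\in C_c^\infty$. By integration by parts, $\mc E_\eps$ is closable on cylinder functions; we use its closure. Put $\partial^*(Gh)=G\,(X,h)_\nabla-D_hG$. We call $\omega$ a \emph{weak gradient} of $F$ if
\[
\int F\,\partial^*(Gh)\,d\nu=\iint Gh\,\omega\,dx\,d\nu
\]
for all cylinder $G$ and smooth $h$.

\begin{Lem}\label{l:domain}
A bounded function vanishing off $\Omega_K^\eps$, with a weak gradient of finite energy, belongs to $\mc D(\mc E_\eps)$.
\end{Lem}
\begin{proof}
Since $\sup_x1/a$ is integrable on $\Omega_K^\eps$, multiplication by $\chi(\|X\|_\Phi^2/n)$ reduces the claim to functions supported in a ball. On balls, $a^{\pm1}$ are bounded. Conditional expectations given finitely many Fourier modes converge in the unweighted energy. It remains to mollify them and multiply by a second cutoff, which is itself a limit of cylinder functions.
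\end{proof}

\begin{Prop}\label{p:fixed}
For initial data as in Theorem~\ref{t:main}, equation \eqref{e:reg} has a unique strong solution, continuous in $\Phi$ up to an explosion time $\zeta_\eps$. The process $X^\eps=2\phi^\eps/\gamma$ is the diffusion of $2\pi\kappa\mc E_\eps$. As $\delta\to0$, $\phi^{\eps,\delta}\to\phi^\eps$ in probability in $H^{-3}$, locally uniformly on $[0,\zeta_\eps)$.
\end{Prop}
\begin{proof}
Balls of $\Phi$ have finite measure and $a^{\pm1}$ are bounded on them. The usual construction for gradient forms \cite{AR}, \cite[Section~IV.4]{MR} therefore applies: the form is quasi-regular and strongly local, and its diffusion lives until the norm explodes. The derivative of $X\mapsto f/a$ has trace $-\gamma\rho_\eps(0)\int f/a$. Integration by parts and the local Fukushima decomposition give $X^\eps(f)$ the drift
\[
\kappa X^\eps\big(\Delta(f/a)\big)-2\pi\kappa\gamma\rho_\eps(0)\int f/a
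\]
and the covariations $4\pi\kappa\int fg/a$ per unit time. By L\'evy's theorem, the martingale part is $\int\sqrt{4\pi\kappa/a}\,dW$ for a cylindrical Brownian motion $W$. This is \eqref{e:reg} with $\xi=\dot W$.

Take any solution $\phi^\eps$, and run the scheme with the same data. Each step is a linear heat equation with smooth positive coefficient, so the scheme is continuous in $H^{-1}$. Let $Z=\phi^{\eps,\delta}-\phi^\eps$, and call the two coefficients $b^\delta$ and $b$. Then
\[
dZ=b^\delta\Delta Z\,dt+(b^\delta-b)(\Delta\phi^\eps-\sigma^2\rho_\eps(0))\,dt+\sigma(\sqrt{b^\delta}-\sqrt b)\,dW .
\]
Stop when $\|Z\|_{-3}\ge1$ or $\|\phi^\eps\|_\Phi\ge n$. Until then, G\aa rding's inequality gives $\langle Z,b^\delta\Delta Z\rangle_{-3}\le C\|Z\|_{-3}^2$. With $t'=\delta\lfloor t/\delta\rfloor$, the $C^3$ norms of $b^\delta-b$ and $\sqrt{b^\delta}-\sqrt b$ are at most $C(\|Z_{t'}\|_{-3}+\|\phi^\eps_t-\phi^\eps_{t'}\|_{-3})$. It\^o's formula for $\|Z\|_{-3}^2$, the Burkholder inequality and Gronwall's lemma show that $Z\to0$. The scheme is a function of the data, so this also proves uniqueness and strong existence.
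\end{proof}

\section{Reading the field from the area}\label{s:read}

Let $Q$ be a dyadic square of side $r$. Set $\hat Q=Q$ if $r\ge\eps$. Otherwise let $\hat Q$ be the largest dyadic square of side less than $\eps$ containing $Q$. With $\hat r$ the side of $\hat Q$, the typical area of $Q$ is
\[
w_Q=r^2\,\hat r^{\gamma^2/2}e^{\gamma m_{\hat Q}} .
\]
In this section $\|\cdot\|_p$ refers to the law of $X$ modulo constants. We start from the logarithmic estimator of \cite{BSS}, and clip it scale by scale to obtain an error bound valid for every field.

\begin{Lem}\label{l:read}
For $\eta\in(0,1)$ there is a smooth function $\Psi_Q$ of $X|_{3Q}$, equal to $m_Q$ if $r<\eps$, such that $\Psi_Q(X+c)=\Psi_Q(X)+c$ and
\[
|\Psi_Q-m_Q|\le\eta\ \text{ everywhere},\qquad \|w_Q\Gamma(\Psi_Q)\|_p\le C_p\,\eta^{-C_p}\quad(1\le p<\infty).
\]
\end{Lem}
\begin{proof}
For a dyadic square $q$ of side $u\ge\eps$, put $z_q=\gamma^{-1}\log(M_\eps(q)/w_q)$. All its moments are bounded, by (G2). Let $k=a\,\rho_\eps*(1/a)$. Jensen's inequality gives
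\begin{equation}\label{e:massenergy}
\Gamma(M_\eps(q))=\gamma^2\int\frac{(\rho_\eps*(\ind_qa))^2}a\,dx\le\gamma^2\int_qka\,dx .
\end{equation}
By Jensen and Cauchy--Schwarz,
\[
\E\Big(\frac{\int_qka}{M_\eps(q)}\Big)^p\le\Big(\E\frac{\int_qk^{2p}a}{w_q}\Big)^{1/2}\Big(\E\frac{w_q}{M_\eps(q)}\Big)^{1/2}\le C_p .
\]
Indeed, after tilting by $a(x)/w_q$, the increments of $X_\eps$ over distance $\eps$ still have bounded mean and variance. Thus $\|w_q\Gamma(\log M_\eps(q))\|_p\le C_p$.

For dyadic $u\in[\eps,r]$, let $\Psi^u$ be $m_Q$ plus the average of $z_q-\E z_q$ over the squares $q\subset Q$ of side $u$. Up to a constant, this is the average of $\gamma^{-1}\log M_\eps(q)$. For $u<\eps$ let $\Psi^u=m_Q$. We claim that for dyadic $u\le r$,
\begin{equation}\label{e:est}
\|w_Q\Gamma(\Psi^u)\|_p\le C_p(r/u)^{C_p},\qquad\|\Psi^u-m_Q\|_p\le C_p(u/r)^{1/3}.
\end{equation}
For $u\ge\eps$, the first bound holds because $\log(w_Q/w_q)$ is Gaussian with mean and variance $O(1+\log(r/u))$. For $u<\eps$, use $\Gamma(m_Q)=r^{-4}\int_Q1/a$ and the same property of $\log(w_Q/(r^2a(x)))$.

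For the second bound, let $n=r/u$ be large and $u\ge\eps$. Cut $Q$ into about $n^{2/3}$ squares $U$ of side about $un^{2/3}$. Discard the $q$ within distance $un^{1/3}$ of their boundaries; they form a fraction $O(n^{-1/3})$. Write $X$ as a sum of independent Dirichlet fields in the $U$'s and a harmonic part. On $3q$, for each remaining $q$, the harmonic part oscillates by $O(n^{-1/3})$ in $L^p$, and removing it changes $z_q$ by at most this oscillation. What remains is an average of about $n^{2/3}$ independent terms with bounded moments. It is within $O(n^{-1/3})$ of its mean in $L^p$, which proves \eqref{e:est}.

Take a dyadic $u_0\asymp\eta^4r$. Put $u_j=2^{-j}u_0$, $\eta_j=(u_j/r)^{1/4}$ and $d_j=\Psi^{u_j}-\Psi^{u_{j+1}}$, choosing $u_0$ so that $2\sum\eta_j\le\eta$. Define the finite sum
\[
\Psi_Q=m_Q+\sum_{j\ge0}\eta_jH(d_j/\eta_j).
\]
Then $|\Psi_Q-m_Q|\le\eta$, and
\[
\partial\Psi_Q=\partial\Psi^{u_0}-\sum_j\big(1-\chi(d_j/\eta_j)\big)\partial d_j .
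\]
By \eqref{e:est}, the event $|d_j|>\eta_j$ has probability smaller than every power of $u_j/r$, while the moments of $w_Q\Gamma(d_j)$ grow polynomially. H\"older's inequality finishes the proof.
\end{proof}

\section{The cell problem}\label{s:cell}

\subsection{The constant $\kappa$}

Let $q$ be a small square and condition on $\mc F_q$. Define $\omega_q$ as the orthogonal projection of $a\ind_q$, for the norm $\E[|\cdot|_q^2\mid\mc F_q]^{1/2}$, on the closure of $\{\ind_q\partial F:F\text{ cylinder}\}$. By (G1), $\omega_q$ is a homogeneous function of the field within distance $\eps$ of $q$, the same on the torus and in the plane. By definition,
\begin{gather}
\E\Big[\int_q\Big(\frac{\omega_q}a-1\Big)\partial F\,dx\Bigm|\mc F_q\Big]=0,\label{e:orth}\\
\E[|\omega_q|_q^2\mid\mc F_q]=\E\Big[\int_q\omega_q\,dx\Bigm|\mc F_q\Big]\le\E[M_\eps(q)\mid\mc F_q].\label{e:proj}
\end{gather}
Identity \eqref{e:orth} extends to limits of gradients.

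Under $\P^\C$ and inside the unit disc, $X(z+t\,\cdot)$ has the law of $X$ plus an independent $N(0,\log\frac1t)$ constant. By this \emph{exact scaling}, for a square $q$ of side $L\eps$ the following quantities do not depend on $\eps$ or on the position of $q$:
\begin{equation}\label{e:kappa}
\kappa_L=\frac{\E^\C|\omega_q|_q^2}{|q|},\qquad\kappa=\inf_{L\ge1}\kappa_L .
\end{equation}
We write $\lim_L$ for a limit along a sequence with $\kappa_L\to\kappa$.

Let $\omega^L$ equal $\omega_q$ on each square $q\subset[0,1]^2$ of the grid $L\eps\Z^2$, and $a$ on the leftover strip. Put $\bar a=\rho_\eps*a=\gamma^{-1}\partial M_\eps(1)$. For $\omega,\omega'$ in the span of $a,\bar a,\omega^L$, set $[\omega,\omega']=|q|^{-1}\E^\C\int_q\omega\omega'/a$. By \eqref{e:orth} and \eqref{e:proj},
\begin{equation}\label{e:brackets}
[a,a]=[\bar a,a]=[\bar a,\omega^L]=1,\qquad[\omega^L,a]=[\omega^L,\omega^L]=\kappa_L .
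\end{equation}

\begin{Lem}
We have $0<\kappa<1$.
\end{Lem}
\begin{proof}
Cauchy--Schwarz in \eqref{e:brackets} gives $1/[\bar a,\bar a]\le\kappa_L\le1$. If $\kappa_3=1$, then $a\ind_q$ is a limit of gradients. Hence $D_kM_\eps(h)=D_hM_\eps(k)$ for $h,k\in C_c^\infty(q)$. This says that $M_\eps(g)=0$ for $g=h\,\rho_\eps*k-k\,\rho_\eps*h$, for almost every field and thus for every field. Differentiating at $X=0$ gives $\rho_\eps*g=0$. Since both factors have compact support, $g=0$. But one can choose $h,k$ with disjoint supports and $h\,\rho_\eps*k\ne0$.
\end{proof}

\begin{Lem}\label{l:lln}
Fix $L$ and $\omega,\omega'$ as above. Let $f$ be bounded and Riemann integrable, and set
\[
Z_\eps=\int f\,\frac{\omega\omega'}a\,dx-[\omega,\omega']\,M(f).
\]
Then $\int_{\Omega_K^\eps}|Z_\eps|\,d\nu\to0$. If $f$ is supported in $S$, then also $\E_S|Z_\eps|\to0$.
\end{Lem}
\begin{proof}
We may assume that $f$ is supported in $S$. Work first under $\P^\C$. Up to an error tending to zero in $L^1$, the integral is $\sum_qf(x_q)g_q$. Here $x_q$ is the center of $q$, and the $g_q$ are rescaled translates of one integrable homogeneous function $g$ of the field in a fixed disc. By exact scaling, the $L^1$ norm of the sum is at most $C\E^\C|g|$. The functions $e^{\gamma X(\psi)}$, with $\psi$ smooth and $\int\psi=1$, are total among such $g$: divide by one of them, and use the totality of exponentials in a Gaussian $L^1$ space. For these functions the convergence is (G3). So $\E^\C|Z_\eps|\to0$.

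The variable $N_\eps=\E[|Z_\eps|\mid\mc F_{2S}]$ is the same homogeneous function of $X|_{3S}$ under both laws. By (G1), it tends to zero in $\P_S$-probability. By \eqref{e:proj},
\[
N_\eps\le C\,\E\big[M(2S)+M_\eps(2S)+|\bar a|_{2S}^2\bigm|\mc F_{2S}\big].
\]
We have $|\bar a|^2_\Lambda\le\int\rho(y)\int a(x)^2/a(x+\eps y)\,dx\,dy$, and (G2) applies for each $y$. Thus $N_\eps\to0$ in $L^p(\P_S)$ for some $p>1$. Finally, \eqref{e:zero} bounds $\int_{\Omega_K^\eps}|Z_\eps|\,d\nu$ by $C\,\E_S[N_\eps/M_\eps(S^*)]$. This tends to zero by H\"older's inequality and (G2).
\end{proof}

\subsection{Correctors in a square}

Set $\varpi^L=\gamma(\kappa^{-1}\omega^L-\bar a)$. We seek small functions whose gradient is close to $\varpi^L$.

\begin{Prop}\label{p:square}
There are functions $R_\eps$, smooth in the directions supported in $S$, such that $\|R_\eps\|_\infty\to0$ and
\[
\lim_L\limsup_{\eps\to0}\E_S|\partial R_\eps-\varpi^L|_S^2=0 .
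\]
\end{Prop}
\begin{proof}
Replace $\omega^L$ by $a$ on the grid squares not contained in $S$; this has a vanishing effect. On each other square, $\omega_S$ is a limit of gradients, so \eqref{e:orth} applies to it. With \eqref{e:proj}, we get $\E^\C\int_S\omega^L\omega_S/a=\E^\C|\omega_S|_S^2$. Therefore
\[
\E^\C|\omega^L-\omega_S|_S^2=\E^\C|\omega^L|_S^2-\E^\C|\omega_S|_S^2\le(\kappa_L-\kappa)|S|+o(1).
\]
The conditional expectation of $|\omega^L-\omega_S|_S^2$ given $\mc F_{2S}$ is at most $4\E[M_\eps(S)\mid\mc F_{2S}]$. The argument of Lemma~\ref{l:lln} thus gives $\lim_L\limsup_\eps\E_S|\omega^L-\omega_S|_S^2=0$.

Choose a finite combination $F$ of cylinder functions, with bounded $\mc F_S$-measurable coefficients, such that $\E_S|\partial F-\omega_S|_S^2\le\eps$. Let $R^0$ be $\gamma\kappa^{-1}F-M_\eps(1)$ minus its conditional mean given $\mc F_S$. Then $R^0$ satisfies the gradient estimate. By Lemma~\ref{l:lln}, $\int_Sf\varpi^L\to\gamma(\kappa_L/\kappa-1)M(f\ind_S)$. Hence $\int_Sf\,\partial R^0\to0$ in $L^1$ for every continuous $f$.

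In the first line of \eqref{e:trace}, approximate the continuous kernel uniformly by sums of products, and use \eqref{e:T} for the other term. Letting $\eps\to0$ and then $u\to0$ gives $\E_S\|\partial R^0\|_{H^{-1}(S)}\to0$. By (G4), $\E_S|R^0|\to0$.

Set $R_\eps=\tau H(R^0/\tau)$, where $\tau=\tau(\eps)\to0$ so slowly that $\P_S(|R^0|>\tau)\to0$. The gradient estimate survives because $|\varpi^L|_S^2$ is uniformly integrable, by Lemma~\ref{l:lln}.
\end{proof}

\section{Localization}\label{s:loc}

The function $R_\eps$ is merely measurable in the field outside $S$. We now give it finite energy on the whole torus. Throughout this section the field has law $\P_S$, and we drop the index.

\begin{Prop}\label{p:loc}
Let $S_0$ be a smaller square concentric with $S$. There are functions $\tilde R_\eps$ with weak gradients such that $\|\tilde R_\eps\|_\infty\to0$ and, for every $L$,
\[
\limsup_{\eps\to0}\E|\partial\tilde R_\eps-\ind_S\varpi^L|_\Lambda^2\le C\limsup_{\eps\to0}\E\big[|\partial R_\eps-\varpi^L|_S^2+|\varpi^L|^2_{S\setminus S_0}\big],
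\]
where $C$ is an absolute constant.
\end{Prop}

\subsection{Observations}

Let $\vartheta=\chi(\eps\|\nabla X_\eps\|_\infty/|\log\eps|^{2/3})$. By Gaussian concentration, $\P(\vartheta\ne1)$ is smaller than every power of $\eps$, so $\E\Gamma(\vartheta)\to0$. We work with $R=\vartheta R_\eps$, which satisfies the same estimates as $R_\eps$, and assume $|R|\le1$.

By the one-dimensional maximal inequality, we can choose a concentric closed square $D=D_\eps$, with boundary in the middle third of $S\setminus S_0$, such that
\begin{equation}\label{e:layer}
\E|\partial R|^2_{S\cap\{\dist(\cdot,\partial D)\le d\}}\le Cd\qquad\text{for all }d>0 .
\end{equation}
A \emph{cell} is a maximal dyadic square $Q$ whose side satisfies $r_Q\le\dist(Q,D)^2/4$. The cells tile $\Lambda\setminus D$, and $r_Q\asymp\dist(Q,D)^2$. The squares $3Q$ avoid $D$ and have bounded overlap.

Let $\theta\in(0,1/100)$, to be chosen below. For each cell take $\Psi_Q$ from Lemma~\ref{l:read} with $\eta=r_Q^{5\theta}$. With independent standard normal variables $n_Q$, define
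\[
Y_Q=\Psi_Q+n_Q,\qquad \mc O=\sigma(X|_D,Y),\qquad e_Q=\Cov(R,\Psi_Q\mid\mc O).
\]
Write $\bar Y=X\ind_D+\sum_QY_Q\ind_Q$ for the observed field. Our function is
\[
\tilde R_\eps=\vartheta\bar R,\qquad\bar R=\E\big[\E[R\mid\mc O]\bigm|X\big].
\]
Outside $D$ its gradient will be controlled by $\sum e_Q\partial\Psi_Q$. We show that $e_Q$ is controlled by the energy of $R$ near $Q$.

\subsection{Screening}

Fix a cell $Q$ of small side $r$. Let $B$ and $N$ be the discs concentric with $Q$ of radii $r^{1-\theta}$ and $2r^{1-\theta}$. They lie in $S\setminus D$. The set $I$ of cells $Q'$ with $3Q'\cap N\ne\emptyset$ has $O(r^{-2\theta})$ elements, all of side comparable to $r$. For a disc $U\subset N$, put $\mc G_U=\mc F_U\vee\sigma(Y)\supset\mc O$. A variable is \emph{negligible} if all its $L^p$ norms are $O(r^k)$ for every $k$, uniformly in $Q$ and $\eps$. An event is negligible if its indicator is.

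Let $\P^*$ be the law of $(X,Y)$ obtained by replacing $\Psi_{Q'}$ with $m_{Q'}$ for $Q'\in I$. The marginal of $X$ is unchanged. Under $\P^*$, the field in $U$ given $\mc G_U$ is Gaussian, with Cameron--Martin space $H_0^1(U)$ and norm
\[
\|h\|_*^2=(h,h)_\nabla+\sum_{Q'\in I}m_{Q'}(h)^2 .
\]
Moreover $d\P/d\P^*=e^V$, where $2V=\sum_I\big((Y_{Q'}-m_{Q'})^2-(Y_{Q'}-\Psi_{Q'})^2\big)$. Since $|\Psi_{Q'}-m_{Q'}|\le Cr^{5\theta}$, the event $|V|>r^\theta$ is negligible under both laws. In particular they have the same negligible events.

Let $\mc G$ be a $\sigma$-field and $k\ge1$. Off a negligible event in $\mc G$, both conditional probabilities of $|V|>r^\theta$ are at most $r^k$. There, Bayes' formula gives, for all $0\le f\le1$,
\begin{equation}\label{e:compare}
\frac{d\P|_{\mc G}}{d\P^*|_{\mc G}}\le2,\qquad\E[f\mid\mc G]\le(1+Cr^\theta)\,\E^*[f\mid\mc G]+r^k .
\end{equation}

\begin{Lem}\label{l:screen}
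The variable $\E[n_Q\mid\mc G_B]-\E[n_Q\mid\mc O]$ is negligible.
\end{Lem}
\begin{proof}
Let $U\subset U'\subset B$ be concentric discs whose radii differ by at least a fixed multiple of $r^{1-\theta}$. Let $G$ be a function of $Y$ and $X|_U$ with $|G|\le1$. We claim that for some function $c(Y)$,
\begin{equation}\label{e:onestep}
\E[G\mid\mc G_{U'}]=c(Y)+O(r^\theta)\quad\text{off a negligible event.}
\end{equation}
By \eqref{e:compare}, it suffices to prove this under $\P^*$. Given $\mc G_{U'}$, we then have $X=Z+g_Y+g$. Here $Z$ is centered Gaussian with a fixed law, and $g_Y\in H_0^1(U')$ is linear in $Y$. The last term $g$ equals $X$ outside $U'$ and satisfies $(g,h)_*=0$ for $h$ compactly supported in $U'$.

If $g_0$ is the outside field extended harmonically, minimality gives $(g-g_0,g-g_0)_\nabla\le\sum_Im_{Q'}(g_0)^2$. So, off a negligible event, the $L^2$ norm of $g$ on the disc midway between $U$ and $U'$ is at most $r^{-C}$.

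Let $\psi$ be a cutoff supported in $U'$ with $|\nabla\psi|\le Cr^{\theta-1}$. Testing the equation against $\psi^2g$ yields
\[
\|\psi g\|_*^2=\frac1{2\pi}\int|\nabla\psi|^2g^2-\sum_{Q'\in I}\frac1{2|Q'|^2}\iint_{Q'\times Q'}(\psi(x)-\psi(y))^2g(x)g(y).
\]
Together with Poincar\'e's inequality on each cell, this gives
\[
r^{-2}\int\psi^2g^2\le C\|\psi g\|_*^2\le Cr^{2\theta-2}\int_{\{\dist(\cdot,\operatorname{supp}\psi)\le Cr\}}g^2 .
\]
Each use of this inequality gains a factor $r^{2\theta}$. After a fixed number of nested cutoffs, we reach one with $\psi=1$ on $U$ and $\|\psi g\|_*\le r$. By Cameron--Martin, deleting $g$ changes the conditional law of $X|_U$ by at most $r$ in total variation. The resulting law depends only on $Y$, which proves \eqref{e:onestep}.

By (G1) and the locality of the observations, $\E[G\mid\mc G_{U'}]$ depends only on $Y$ and on the field within distance $Cr$ of $U'$. We may therefore truncate the error in \eqref{e:onestep} at $Cr^\theta$ and apply \eqref{e:onestep} to it, with a larger pair of discs. Start with $n_Q=Y_Q-\Psi_Q$ truncated at $r^{-\theta}$, and use $k$ nested discs ending with $B$. Then $\E[n_Q\mid\mc G_B]$ is within $C_kr^{(k-1)\theta}$ of a function of $Y$, up to a negligible variable. Since $k$ is arbitrary, the lemma follows.
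\end{proof}

\begin{Lem}\label{l:influence}
If $\theta$ is small enough, then
\[
\E[e_Q^2\,\Gamma(\Psi_Q)]\le Cr^{-1/4}\,\E|\partial R|_B^2+Cr^3 .
\]
\end{Lem}
\begin{proof}
Let $w$ be $w_Q$ with $m_{\hat Q}$ replaced by the average of $\bar Y$ over $\hat Q$. It is $\mc O$-measurable, and $(w/w_Q)^{\pm1}$ have bounded moments. Put $T_B=r^{-\theta}M_\eps(B)+T(\exp(-r^{-\theta}))$. We first show that for any $k$, if $\theta$ is small enough, then with probability $1-O(r^k)$,
\begin{equation}\label{e:weights}
\Gamma(\Psi_Q)\le r^{-1/10}w^{-1},\qquad\E^*[T_B\mid\mc G_N]\le r^{-1/10}w .
\end{equation}
By Markov's inequality, it is enough to bound the $L^p$ norms of $w_Q\Gamma(\Psi_Q)$ and $\E^*[T_B\mid\mc G_N]/w_Q$ under $\P^*$ by $C_pr^{-C_p\theta}$. The first bound is Lemma~\ref{l:read}. In the second, the term $T(\exp(-r^{-\theta}))$ can be left out: by \eqref{e:T}, its conditional expectation is below every power of $r$ off a negligible event.

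For $x\in B$, let $\mu$ and $v$ be the conditional mean and variance of $X_\eps(x)$ given $\mc G_N$ under $\P^*$. Then
\[
\frac{r^2\,\E^*[a(x)\mid\mc G_N]}{w_Q}=c_\rho\exp\Big(\gamma(\mu-m_{\hat Q})+\frac{\gamma^2}2\big(v-\log\tfrac{\hat r}\eps\big)\Big),
\]
and $\mu-m_{\hat Q}$ is centered Gaussian. With $b=1+\theta\log\frac1r$, it suffices to check that
\begin{equation}\label{e:var}
v=\log(\hat r/\eps)+O(b),\qquad\Var(\mu-m_{\hat Q})=O(b).
\end{equation}
The covariance of $X$ gives $\Var(X_\eps(x)-m_{\hat Q})\le\log(\hat r/\eps)+O(b)$. If $r<\eps$, comparison with the Dirichlet field in $N$ gives $v=O(b)$, and \eqref{e:var} follows. If $r\ge\eps$, take $h=\log_+(r/(|\cdot-x|\vee\eps))$. Then
\[
v\ge\frac{(\rho_\eps*h(x))^2}{\|h\|_*^2}\ge\log(r/\eps)-C .
\]
Now \eqref{e:var} follows from $\Var(X_\eps(x)-Y_Q)=v+\Var(\mu-Y_Q)$. This proves \eqref{e:weights}.

Set $R_B=\E^*[R\mid\mc G_B]$ and $Z=\E[|R-R_B|\mid\mc G_N]$. We have $e_Q=-\Cov(R,n_Q\mid\mc O)$. The contribution of the bounded $\mc G_B$-measurable variable $R_B$ is negligible by Lemma~\ref{l:screen}. Since $n_Q$ has Gaussian tails,
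\begin{equation}\label{e:eZ}
|e_Q|\le r^{-\theta}\,\E[Z\mid\mc O]+\text{a negligible variable}.
\end{equation}
Apply (G4) under $\P^*(\cdot\mid\mc G_B)$, whose covariance is dominated by the Dirichlet one. Then use \eqref{e:trace} and Cauchy--Schwarz:
\[
\E^*[|R-R_B|\mid\mc G_N]^2\le C\,\E^*[T_B\mid\mc G_N]\;\E^*[|\partial R|_B^2\mid\mc G_N].
\]
By \eqref{e:compare} and \eqref{e:weights}, there is an event in $\mc G_N$ of probability $1-O(r^k)$ on which the density in \eqref{e:compare} is at most $2$ and
\[
Z^2/w\le Cr^{-1/10}\,\E^*[|\partial R|_B^2\mid\mc G_N]+Cr^{2k}/w .
\]
Integrated over this event, the first term is at most $Cr^{-1/10}\E|\partial R|_B^2$. Since $w$ is $\mc O$-measurable, \eqref{e:eZ} and the first bound in \eqref{e:weights} give the main term $Cr^{-1/5-2\theta}\E|\partial R|_B^2$.

For the exceptional events, $Z\le2$ and $e_Q$ has bounded moments. The $L^4$ norms of $1/w$ and $\Gamma(\Psi_Q)$ are at most $Cr^{-C_0}$, with $C_0$ independent of $\theta$. So these events contribute $O(r^3)$ if we choose $k$ large and then $\theta$ small.
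\end{proof}

\subsection{Proof of localization}

There are at most $r^{-2}$ cells of side $r$. Their discs $B$ overlap $O(r^{-2\theta})$ times and lie within distance $Cr^{1/2}$ of $\partial D$. By \eqref{e:layer} and Lemma~\ref{l:influence}, for small $r$,
\[
\sum_{r_Q=r}\E[e_Q^2\,\Gamma(\Psi_Q)]\le C\big(r^{1/4-2\theta}+r\big).
\]
This is summable over dyadic $r$, uniformly in $\eps$. For each fixed $r$, the sum is also $O(\|R\|_\infty^2)$. Hence
\begin{equation}\label{e:outside}
\sum_Q\E[e_Q^2\,\Gamma(\Psi_Q)]\longrightarrow0\qquad(\eps\to0).
\end{equation}

\begin{Lem}\label{l:grad}
The function $\bar R$ has the weak gradient
\[
\partial\bar R=\E\Big[\ind_D\,\E[\partial R\mid\mc O]+\sum_Qe_Q\,\partial\Psi_Q\Bigm|X\Big].
\]
\end{Lem}
\begin{proof}
We must exclude a singular term on $\partial D$. Fix $\eps$ and a smooth $h$. Write $h=h_1+h_2$, where $h_1=h$ within distance $d$ of $D$, $h_1=0$ beyond distance $2d$, and $|\Delta h_1|\le Cd^{-2}$. Regard $\hat R=\E[R\mid\mc O]$ as a function of $X$ and $(n_Q)$.

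A shift along $h_2$ preserves $X|_D$ and changes finitely many $Y_Q$. Bayes' formula gives $\partial\hat R/\partial Y_Q=e_Q$, so $D_{h_2}\hat R=\sum e_QD_{h_2}\Psi_Q$.

For small $d$, a shift along $h_1$ affects only cells with $r_Q<\eps$, where $\Psi_Q$ is linear. It acts on the observations by a deterministic translation. The Cameron--Martin formula therefore gives
\[
D_{h_1}\hat R=\E[D_{h_1}R\mid\mc O]-\Cov\big(R,(X,h_1)_\nabla\bigm|\mc O\big).
\]
Here $2\pi(X,h_1)_\nabla=-X(\Delta h_1)$, and $\bar Y(\Delta h_1)$ is $\mc O$-measurable. By Poincar\'e's inequality on each cell,
\[
\E\big[(X-\bar Y)(\Delta h_1)^2\big]\le C\sum_Qr_Q^2\int_Q|\Delta h_1|^2\le Cd^4\cdot d^{-4}\cdot d .
\]
So the covariance tends to zero in $L^2$ as $d\to0$. The other terms converge, since the series in \eqref{e:outside} is finite. Average over $(n_Q)$ and pass to the limit in the integration-by-parts identity.
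\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:loc}]
Clearly $\|\tilde R_\eps\|_\infty\le\|R_\eps\|_\infty$. The terms $\bar R\,\partial\vartheta$ and $(1-\vartheta)\ind_S\varpi^L$ have vanishing norm. Outside $D$, the energy of $\bar R$ tends to zero by Lemma~\ref{l:grad}, bounded overlap and \eqref{e:outside}.

Let $D^-\supset S_0$ be the set of points of $D$ at distance more than $3L\eps$ from $\partial D$. There $a$ and $\varpi^L$ are functions of $X|_D$. Jensen's inequality gives
\[
\E|\partial\bar R-\varpi^L|^2_{D^-}\le\E|\partial R-\varpi^L|^2_{D^-}.
\]
For $x\in D\setminus D^-$, choose $x'$ with $|x-x'|\le2\eps$ such that $a(x')$ is a function of $X|_D$. On the support of $\vartheta$, we have $(a(x)/a(x'))^{\pm1}\le\eps^{-o(1)}$. Both $\partial R$ and $\vartheta\,\partial\bar R$ vanish off this support. Jensen's inequality with the weight $1/a(x')$, followed by \eqref{e:layer}, gives
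\[
\E|\vartheta\,\partial\bar R|^2_{D\setminus D^-}\le\eps^{-o(1)}\,\E|\partial R|^2_{D\setminus D^-}\le\eps^{1-o(1)}.\qedhere
\]
\end{proof}

\section{Convergence of the Dirichlet forms}

\subsection{Upper bound}

\begin{Prop}\label{p:upper}
Let $F\in\mc C$ and $\eta>0$. There are $K$, $L$ with $\kappa_L\le\kappa+\eta$, and $F_\eps\in\mc D(\mc E_\eps)$ vanishing off $\Omega_K^\eps$, such that $F_\eps\to F$ in $L^2(\nu)$ and
\[
\limsup_{\eps\to0}\int_{\Omega_K^\eps}|\partial F_\eps-\kappa^{-1}DF\,\omega^L|_\Lambda^2\,d\nu\le\eta .
\]
In particular, $\limsup_\eps\kappa\mc E_\eps(F_\eps)\le\mc E(F)+o_\eta(1)$.
\end{Prop}
\begin{proof}
Write $F=q((M(f_j))_j)$. Partition $\Lambda$ into equal dyadic squares $S$ with centers $x_S$, and let $\tilde R^S$ be given by Proposition~\ref{p:loc}. Set $\Theta=\prod_S\chi(\Psi_S/n)$, where $\Psi_S$ comes from Lemma~\ref{l:read} with accuracy $1/2$. On the support of $\Theta$ all the $m_S$ are bounded, so $\nu\le C\P_S$ there for every $S$. Also $\mc E_\eps(\Theta)$ is bounded in $\eps$. Define
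\[
F_\eps=q\Big(\Big(M_\eps(f_j)+\Theta\sum_Sf_j(x_S)\tilde R^S\Big)_j\Big).
\]
For small $\eps$ this vanishes off $\Omega_K^\eps$, with $K$ depending only on $q$, and it converges to $F$. The gradient of the $j$-th argument differs from $\gamma\kappa^{-1}f_j\omega^L$ by
\begin{multline*}
\gamma\big(\rho_\eps*(f_ja)-f_j\bar a\big)+\partial\Theta\sum_Sf_j(x_S)\tilde R^S\\
+\Big(\Theta\sum_Sf_j(x_S)\ind_S-f_j\Big)\varpi^L+\Theta\sum_Sf_j(x_S)\big(\partial\tilde R^S-\ind_S\varpi^L\big).
\end{multline*}
The first term is $O(\eps)\bar a$, and the second tends to zero because $\|\tilde R^S\|_\infty\to0$. By Lemma~\ref{l:lln}, the limiting norm of the third is small if the partition is fine and then $n$ is large. This holds uniformly in $L$, since $[\varpi^L,\varpi^L]$ is bounded.

Fix these choices. By Propositions~\ref{p:square} and~\ref{p:loc} and Lemma~\ref{l:lln}, the fourth term is small if each $S_0$ is close to $S$ and $\kappa_L$ is close to $\kappa$. The chain rule gives the estimate, and Lemma~\ref{l:domain} puts $F_\eps$ in the domain. The last assertion follows from Lemma~\ref{l:lln} and \eqref{e:brackets}.
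\end{proof}

\subsection{Lower bound}

We need a criterion for membership in the limiting domain. Its proof uses the Brascamp--Lieb inequality \cite{BL}: for a probability density $e^{-W}$ with $W''>0$, one has $\Var F\le\E\langle\nabla F,(W'')^{-1}\nabla F\rangle$.

\begin{Lem}\label{l:dense}
Let $F\in L^2(\nu)$ be bounded. Suppose that $\int M(u^2)\,d\nu<\infty$ and that $D_hF=M(uh)$ weakly for every smooth $h$. Then $F\in\mc D(\mc E)$.
\end{Lem}
\begin{proof}
Use $m=M(1)$ in place of the zero mode, so that $dc=dm/(\gamma m)$. We have $|\gamma m\,\partial_mF|^2\le mM(u^2)$. As $F\in L^2(\nu)$, it follows that $F\to0$ when $m\to0$, for almost every $X^0$. Hardy's inequality gives $\int F^2/m\,d\nu<\infty$. Cutoffs in $\log m$ therefore keep the energy bounded. Since $\mc E$ is closed, it suffices to treat $F$ supported where $m$ lies in a compact subset of $(0,\infty)$, and to show that $\mc E(F)\le\int M(u^2)\,d\nu$.

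Given $X$, let $\Pi$ be a Poisson process of intensity $nM$. Given $\Pi\ne\emptyset$, the field has a probability law $\P_\Pi$. By Girsanov's theorem it is equivalent to a shifted GFF, and hence to a product measure on the Fourier modes. Condition also on all but finitely many modes, leaving the zero mode free. The remaining field $h$ has log-density
\[
-\tfrac12(h,h)_\nabla+\gamma\Pi(h)-nM(1)+\text{const},
\]
whose negative Hessian dominates $k\mapsto n\gamma^2M(k^2)$. Apply Brascamp--Lieb, and let the number of free modes grow. Since the tail $\sigma$-field is trivial, for bounded $g$ we obtain
\begin{equation}\label{e:BL}
\Var_\Pi F\le\frac{\E_\Pi M(u^2)}{n\gamma^2},\qquad\Var_\Pi M(g)\le\frac{\E_\Pi M(g^2)}n .
\end{equation}

Let $\hat F(\Pi)=\E_\Pi F$, with $\hat F(\emptyset)=0$, and set
\[
F_n=\E[\hat F(\Pi)\mid X]=e^{-nm}\sum_{k\ge1}\frac{n^k}{k!}M^{\otimes k}(\hat F).
\]
By \eqref{e:BL}, $F_n\to F$ in $L^2$. The product of $F_n$ with a compactly supported cutoff in $m$ belongs to $\mc D(\mc E)$. To see this, truncate the series and approximate its bounded kernels by sums of products of smooth functions. Its gradient is computed from
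\[
DF_n(x)=\gamma n\,\E[g_\Pi(x)\mid X],\qquad g_\Pi(x)=\hat F(\Pi+\delta_x)-\hat F(\Pi).
\]
For $\Pi\ne\emptyset$, Mecke's formula gives $\E_\Pi M(g_\Pi^2)=\Cov_\Pi(F,M(g_\Pi))$. By \eqref{e:BL}, $\gamma^2n^2\E_\Pi M(g_\Pi^2)\le\E_\Pi M(u^2)$. The empty configuration is handled by Mecke's formula and Jensen's inequality. Altogether,
\[
\int M(|DF_n|^2)\,d\nu\le\int M(u^2)\,d\nu+\gamma^2n^2\int F^2me^{-nm}\,d\nu .
\]
The last term tends to zero. Choose the cutoff equal to $1$ on the support of $F$, and use lower semicontinuity of $\mc E$.
\end{proof}

\begin{Prop}\label{p:lower}
Let $F_\eps\in\mc D(\mc E_\eps)$ be uniformly bounded, with bounded energies, and let $F_\eps\to F$ weakly in $L^2(\nu)$. Then $F\in\mc D(\mc E)$ and $\mc E(F)\le\liminf\kappa\mc E_\eps(F_\eps)$.
\end{Prop}
\begin{proof}
Let $V=\sum G_kh_k$ be a finite sum with $h_k$ smooth. If the $G_k$ are cylinder functions, integration by parts gives
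\[
\Big|\int F_\eps\,\partial^*V\,d\nu\Big|^2\le\mc E_\eps(F_\eps)\int M_\eps(V^2)\,d\nu .
\]
Pass to the limit. The Riesz representation theorem and Lemma~\ref{l:dense} show that $F\in\mc D(\mc E)$.

Now take $G_k\in\mc C$, and let $G_k^\eps$ be the same functions of $M_\eps$. Let $h_k^\eps$ be $h_k$ frozen at the centers of the grid squares, and put $V_\eps=\sum G_k^\eps h_k^\eps$. The integration by parts of \cite[Section~2]{DS} gives
\[
\int M(V\,DF)\,d\nu=\int F\,\partial^*V\,d\nu=\lim_{\eps\to0}\iint V_\eps\,\partial F_\eps\,dx\,d\nu .
\]
Apply \eqref{e:orth} to $F_\eps G_k^\eps$ in each grid square:
\[
\iint V_\eps\Big(\frac{\omega^L}a-1\Big)\partial F_\eps\,dx\,d\nu=-\sum_k\int F_\eps\int h_k^\eps\Big(\frac{\omega^L}a-1\Big)\partial G_k^\eps\,dx\,d\nu .
\]
The right side tends to zero by Lemma~\ref{l:lln}. Indeed, $F_\eps$ is bounded, $\partial M_\eps(f)=\gamma(f+O(\eps))\bar a$, and $[\bar a,\omega^L-a]=0$. We may thus insert the factor $\omega^L/a$ in the previous limit. Cauchy--Schwarz and Lemma~\ref{l:lln} give
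\[
\Big|\int M(V\,DF)\,d\nu\Big|^2\le\kappa_L\liminf\mc E_\eps(F_\eps)\int M(V^2)\,d\nu .
\]
Such $V$ are dense in $L^2(M(dx)\,d\nu)$. Optimize over $V$ and $L$.
\end{proof}

\begin{Cor}\label{c:res}
The generators of $\kappa\mc E_\eps$ converge to that of $\mc E$ in the strong resolvent sense on $L^2(\nu)$.
\end{Cor}
\begin{proof}
For bounded $G\in L^2(\nu)$, the resolvent $U_\eps$ minimizes $\kappa\mc E_\eps(U)+\|U-G\|_2^2$, and $|U_\eps|\le\|G\|_\infty$. By Proposition~\ref{p:upper}, the upper limit of the minima is at most the minimum for $\mc E$. By Proposition~\ref{p:lower}, every weak limit point of $U_\eps$ is then the minimizer $U$ for $\mc E$, and $\|U_\eps-G\|_2\to\|U-G\|_2$. Hence $U_\eps\to U$ strongly.
\end{proof}

\section{Convergence of the processes}

We prove Theorem~\ref{t:main}. By approximation in total variation, we may assume that the initial law has a bounded density with respect to $\nu$. Then the law of $X^\eps_t$ is at most $C\nu$ for all $t$ and $\eps$. Functions are set to zero after the lifetime. Let $P^\eps_t$ and $P_t$ be the two semigroups.

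\subsection{Tightness and identification}

Let $F\in\mc D(\mc E_\eps)$ be continuous. By strong locality, $F(X_t^\eps)$ is continuous on $[0,\infty)$. We use the Lyons--Zheng decomposition \cite{FOT,CF}. Under the initial measure $\nu$ and on $\{t<\zeta_\eps\}$, the increment $F(X_t^\eps)-F(X_0^\eps)$ is half the difference of its martingale part and the time reversal of that part. The martingale has bracket $4\pi\kappa\int_0^t\Gamma(F)(X^\eps_u)\,du$. For $1<p<4/\gamma^2$ and $t'<t$, this gives
\[
\E\big[|F(X_t^\eps)-F(X_{t'}^\eps)|^{2p};\,t<\zeta_\eps\big]\le C(t-t')^p\int\Gamma(F)^p\,d\nu .
\]
Dyadic chaining inside $[0,\zeta_\eps)$ yields, for some $\alpha>0$,
\begin{equation}\label{e:LZ}
\E\|F(X^\eps_\cdot)\|^{2p}_{C^\alpha[0,T]}\le C_T\int\big(|F|^{2p}+\Gamma(F)^p\big)\,d\nu .
\end{equation}

The computation following \eqref{e:massenergy} shows that $\Gamma(M_\eps(f))/M_\eps(1)$ has bounded moments of all orders. So \eqref{e:LZ} applies uniformly to each function of $\mc C$ evaluated at $M_\eps$. Hence $A^\eps$ is tight in $C([0,\infty),\mc X_\partial)$, where $\mc X_\partial$ is the one-point compactification of $\mc X$. It also follows that the total area leaves every compact interval before an explosion.

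For the field, let $J=j(M_\eps(1))$ with $j\in C_c^\infty(0,\infty)$, and let $Q$ be dyadic of side $r$. On $\Omega_K^\eps$,
\[
\Gamma(\Psi_Q)\le K\,w_Q\Gamma(\Psi_Q)\frac{M_\eps(1)}{w_Q},\qquad m_Q=\big(m_Q-\gamma^{-1}\log M_\eps(1)\big)+O(1).
\]
The first right side and the expression in parentheses do not depend on the zero mode. By Lemma~\ref{l:read} and (G2), for fixed $\eta$ the energy $\Gamma(\Psi_Q)$ has norm $O(r^{-C})$ in $L^{p'}(\Omega_K^\eps)$, for some $p'>p$. Also, the measure of $\Omega_K^\eps\cap\{|\Psi_Q|>r^{-s/2}\}$ is smaller than every power of $r$.

Apply \eqref{e:LZ} to $J\Psi_Q$. Since $\eta$ is arbitrary, $(Jm_Q)(X^\eps)$ is tight for each $Q$. Next apply it to $J\cdot(|\Psi_Q|-r^{-s/2})_+$ and sum over all $Q$. This shows that
\[
\sup_{t\le T}\ \sup_Q\ r_Q^{s/2}\,|(Jm_Q)(X^\eps_t)|
\]
is tight. The Haar component of $X$ at scale $r$ has $H^{-s}$ norm at most $Cr^s\max_{r_Q=r}|m_Q|$. Therefore $J(X^\eps)X^\eps$ is tight in $C([0,\infty),H^{-s})$.

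By Corollary~\ref{c:res}, $P_t^\eps\to P_t$ strongly. So for bounded $G_i\in L^2(\nu)$,
\begin{equation}\label{e:fdd}
\E\prod_iG_i(X^\eps_{t_i})\longrightarrow\E\prod_iG_i(\mathbf M^{-1}A_{t_i}).
\end{equation}
At fixed times we may replace $M_\eps$ by $M$ in compactly supported test functions, since the laws are bounded by $C\nu$. Hence $(A^\eps,J(X^\eps)X^\eps)$ converges in law to a continuous version of $(A,j(A(1))\mathbf M^{-1}A)$.

Take $j=1$ near $[1/K,K]$. By \eqref{e:weak}, $A(1)$ is a nondegenerate diffusion on $(0,\infty)$, so it crosses a level immediately after hitting it. Stopping at level $K$ is thus almost surely a continuous operation. This proves (i).

\subsection{Independence of the noise}

\begin{Lem}\label{l:noise}
Let $G\in L^2(\nu)$ and $t>0$. For measures $\pi_\eps\le C\nu$ of mass at most one,
\[
\iint|\partial P^\eps_tG|\,a^{-1/2}\,dx\,d\pi_\eps\longrightarrow0 .
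\]
\end{Lem}
\begin{proof}
Write $U_\eps=P_t^\eps G$. By Corollary~\ref{c:res} and the spectral theorem, $U_\eps$ and its image under the generator both converge in $L^2$. For $F$ and $F_\eps$ as in Proposition~\ref{p:upper}, expanding the square gives
\[
\limsup_{\eps\to0}\kappa\mc E_\eps(U_\eps-F_\eps)\le\mc E(P_tG-F)+o_\eta(1).
\]
This can be made arbitrarily small. Since $\int|\omega|a^{-1/2}dx\le|\omega|_\Lambda$, it remains to show that $\int|\omega^L|a^{-1/2}dx\to0$ in $L^1(\Omega_K^\eps)$ for fixed $L$.

This quantity is bounded in $L^2(\Omega_K^\eps)$ by Lemma~\ref{l:lln}, so convergence in measure suffices. Its integrand is multiplied by $e^{\gamma c/2}$ when $c$ is added to the field. Exact scaling therefore gives
\[
\E^\C\int_S|\omega^L|a^{-1/2}\,dx\le C_L\,\eps^{\gamma^2/4}\,\eps^{-\gamma^2/8}\longrightarrow0 ,
\]
and (G1) transfers the convergence in measure to the torus.
\end{proof}

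\begin{proof}[Proof of Theorem~\ref{t:main} (ii) and (iii)]
For bounded deterministic $k(t,x)$, set
\[
Z_t=\exp\Big(i\int_0^t\!\!\int k\,dW+\frac12\int_0^t\!\!\int k^2\Big).
\]
This martingale is bounded on finite intervals. For $t'<t$ and bounded $G\in L^2(\nu)$, the Fukushima decomposition gives
\[
G(X^\eps_t)=P^\eps_{t-t'}G(X^\eps_{t'})+\sqrt{4\pi\kappa}\int_{t'}^t\!\!\int\big(a^{-1/2}\,\partial P^\eps_{t-u}G\big)(X_u^\eps)\,dW_u .
\]
The covariation of this integral with $Z$ tends to zero in $L^1$. This follows from Lemma~\ref{l:noise} and dominated convergence, using $\mc E_\eps(P_u^\eps G)\le C/u$. Thus, uniformly over variables $|V|\le1$ known at time $t'$,
\[
\E[VZ_tG(X_t^\eps)]=\E[VZ_{t'}\,P_{t-t'}G(X_{t'}^\eps)]+o(1).
\]
By backward induction, inserting $Z_T$ on the left of \eqref{e:fdd} does not change the limit. Every joint limit is therefore a product law.

Suppose that a subsequence of the stopped $A^\eps$ converged in probability. Its limit $A$ would be a function of $(\phi_0,\xi)$, while $(\phi_0,A)$ would be independent of $\xi$. So $A$ would be a function of $\phi_0$ alone. This contradicts \eqref{e:weak} with $f=1$ as soon as $\P(1/K<A_0(1)<K)>0$. This proves (ii).

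For (iii), use Proposition~\ref{p:fixed} to choose $\delta_0(\eps)$ as follows. For $\delta\le\delta_0(\eps)$, with probability at least $1-\eps$, the scheme and its area measure stay within $\eps$ of $(\phi^\eps,A^\eps)$ until time $1/\eps$ or until the latter is stopped at level $1/\eps$. Both processes then have the same limit, jointly with $\xi$.
\end{proof}

\section{Questions and open problems}

\paragraph{Mollified noise.} Our proof uses the reversibility of \eqref{e:reg}. The Wong--Zakai approximation of \cite[Question~8]{DS}, in which only the noise is mollified, is not covered.

\noindent{\bf Question 1.} Does it converge in law to the SRF, possibly with a renormalized value of $\sigma$?

\paragraph{Rates.} Subadditivity gives no speed of convergence, and the function $\delta_0$ is not explicit.

\noindent{\bf Question 2.} Does $\kappa_L-\kappa$ decay like a power of $L$? Can $\delta_0(\eps)$ be taken to be a power of $\eps$?

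\paragraph{Curved surfaces.} On a general surface the SRF contains the curvature of the reference metric with the factor $1+\sigma^2/4\pi$ \cite[Section~4]{DS}.

\noindent{\bf Question 3.} Does Theorem~\ref{t:main} hold there with the same constant $\kappa$?

\end{document}
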